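\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Least non-residues over function fields]{Least non-residues and large values of $L(1,\chi)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Riemann Hypothesis over function fields shows that the units modulo a polynomial $Q$ of degree $n$ are generated by the primes of degree at most $2\log_q n+1$. We remove the factor $2$, and so obtain the true asymptotic, whenever the prime factors of $Q$ have degree $o(\log n)$. For $Q=t^n$ the degree needed is $\log_q n$ plus a term of exact order $\sqrt{\log n}$. This term is larger than random models allow. It leads to values of $L(1,\chi)$ exceeding the maximum predicted by the heuristics of Montgomery--Vaughan and Granville--Soundararajan.
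\end{abstract}

\maketitle

\section{Introduction}

We first describe the problem of the least non-residue in $\F_q[t]$, together with its counterpart for the integers. The other two parts of the introduction state our results.

\subsection{An introduction to non-residues over function fields}

Fix a power $q$ of a prime $p$. Implied constants may depend on $q$. A \emph{prime} $P$ is a monic irreducible polynomial in $\F_q[t]$, and $|F|=q^{\deg F}$. We put $\Lambda(F)=\deg P$ if $F$ is a power of a prime $P$, and $\Lambda(F)=0$ otherwise.

Granville, Harper and Soundararajan \cite{GHS} studied the mean values of a multiplicative function on $\F_q[t]$ through its averages on prime powers. For a character $\chi$ these two quantities are
\[
\sigma_\chi(k)=\frac1{q^k}\sum_{\substack{F\text{ monic}\\ \deg F=k}}\chi(F),
\qquad
b_\chi(k)=\frac1{q^k}\sum_{\substack{F\text{ monic}\\ \deg F=k}}\Lambda(F)\chi(F),
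\]
and they are related by
\begin{equation}\label{gen}
\sum_{k\ge0}\sigma_\chi(k)z^k=\exp\Big(\sum_{k\ge1}\frac{b_\chi(k)}k z^k\Big).
\end{equation}
Their form of Hal\'asz's theorem gives cancellation in $\sigma_\chi$ unless $\chi$ imitates $1$, or a twist of $1$, on the primes. The first question about a non-principal character is therefore how long such an imitation can last.

For a non-principal character $\chi$ modulo $Q$, let $k(\chi)$ be the least degree of a prime $P\nmid Q$ with $\chi(P)\ne1$. Let $K(Q)$ be the least $K\geq 0$ such that the primes $P\nmid Q$ of degree at most $K$ generate $(\F_q[t]/Q)^*$. Thus $K(Q)$ is the maximum of $k(\chi)$, and the maximum is attained by a character of prime order.

Over the integers, the Generalized Riemann Hypothesis implies that the units modulo $Q$ are generated by the primes up to $O((\log Q)^2)$; see \cite{Ankeny,Bach}. The exponent $2$ is expected to be replaceable by $1+o(1)$. Indeed, Bach and Huelsbergen \cite{BH} conjecture that the worst case is of order $\log Q\log\log Q$. For the least quadratic non-residue, conditional improvements have been obtained by adding a pair correlation hypothesis to GRH \cite{KLM}.

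Over function fields, Weil's theorem \cite{Weil,Rosen} gives
\begin{equation}\label{weil}
|b_\chi(k)|\le(n-1)q^{-k/2}
\end{equation}
for a non-principal character to a modulus of degree $n$. If $k<k(\chi)$ then $q^kb_\chi(k)\ge q^k-n$, which together with \eqref{weil} forces $q^{k/2}\le n$. Hence
\begin{equation}\label{ankeny}
K(Q)\le2\log_qn+1,\qquad n=\deg Q.
\end{equation}
This is the analogue of the GRH bound; see \cite{Hsu,Wan}.

Now suppose that the values $\chi(P)$ behave like independent random variables. There are at most $q^n$ characters modulo $Q$, and $\asymp q^K/K$ primes of degree at most $K$. This suggests that
\begin{equation}\label{model}
K(Q)\le\log_qn+\log_q\log n+O(1).
\end{equation}
Nothing smaller can hold for $Q=t^n$, because $(\F_q[t]/t^n)^*$ needs $\gg n$ generators. In this respect it is quite unlike $(\Z/p^n\Z)^*$. Even for this modulus we know of no earlier improvement of the factor $2$ in \eqref{ankeny}.

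\subsection{Least non-residues beyond the Riemann Hypothesis}

Our main result shows that, for smooth moduli, the leading term in \eqref{model} is right and the second term is wrong.

\begin{theorem}\label{main}
Let $Q\in\F_q[t]$ be non-constant. Let $d$ be the largest degree of a prime factor of $Q$, and let $E$ be the largest exponent in its factorization. Put $m=\log_qE$. Then
\[
m+\sqrt m-\log_q(m+1)-O(1)\le K(Q)\le m+O\big(\sqrt{dm}+d\big).
\]
\end{theorem}

The product $\rad Q$ of the primes dividing $Q$ has degree less than $q^{d+1}$. So $\log_qn-d-1\le m\le\log_qn$, where $n=\deg Q$, and we deduce the following.

\begin{corollary}\label{smooth}
Let $0<\delta\le1$. If $Q$ has degree $n\ge2$, and every prime factor of $Q$ has degree at most $\delta\log_qn$, then
\[
K(Q)=\big(1+O(\sqrt\delta)\big)\log_qn.
\]
\end{corollary}

In terms of norms, if the prime factors of $Q$ have size $(\log|Q|)^{o(1)}$, then the primes of size at most $(\log|Q|)^{1+o(1)}$ generate the units modulo $Q$.

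Weil's bound cannot be improved for a single degree $k$ (see Example 4). We gain by comparing many degrees, and for polynomials the comparison takes an exact form. For $f\in\F_q(t)$ write
\[
T_kf(x)=f(x)+f(x^q)+\dots+f(x^{q^{k-1}}).
\]
For $x\in\F_{q^k}$ this is the trace of $f(x)$ to $\F_q$.

\begin{theorem}\label{budget}
Let $f\in\F_q[t]$ have degree $n$ with $q\nmid n$, and put $M=\lfloor\log_qn\rfloor$. Let $S$ be the set of integers $k>M$ for which $T_kf$ is constant on $\F_{q^k}$. Then
\begin{equation}\label{ineq}
\sum_{k\in S}(k-M)\le M.
\end{equation}
Conversely, let $M\ge1$, and let $S$ be any set of integers greater than $M$ satisfying \eqref{ineq}. Then there is $f\in\F_q[t]$, of degree prime to $p$ and at most $8q^M$, such that $T_kf$ vanishes on $\F_{q^k}$ for every $k\in S$.
\end{theorem}

Weil's bound says that each individual excess $k-M$ is at most about $M$. Theorem \ref{budget} says that the same is true of their sum. It gives a more precise upper bound for the modulus $t^n$.

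\begin{corollary}\label{tn}
For $n\ge q$ and $m=\log_qn$ we have
\[
m+\sqrt m-\log_qm-O(1)\le K(t^n)\le m+\sqrt{2m}+O(1).
\]
\end{corollary}

Thus for $Q=t^n$ the primes must be taken up to size $(\log|Q|)\exp(c\sqrt{\log\log|Q|})$, with $c\asymp1$. This exceeds $\log|Q|$ times any power of $\log\log|Q|$, so the analogue of the conjecture of Bach and Huelsbergen is false.

\subsection{Large values of $L(1,\chi)$ over function fields}

Littlewood \cite{Littlewood} showed on GRH that $|L(1,\chi)|\le(2e^\gamma+o(1))\log\log Q$ for characters modulo an integer $Q$. Random Euler products led Montgomery and Vaughan \cite{MV}, and Granville and Soundararajan \cite{GS1,GS2}, to predict that the true maximum is
\[
e^\gamma\big(\log\log Q+\log\log\log Q+O(1)\big).
\]
The same is predicted for $|\zeta(1+it)|$ with $1\le t\le Q$. Values of this size are known to occur \cite{AMMP}. For conductors of degree $n$ over $\F_q[t]$, the corresponding prediction is
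\begin{equation}\label{Lmodel}
e^\gamma\big(\log_qn+\log_q\log n+O(1)\big).
\end{equation}
Lumley \cite{Lumley} conjectured this for quadratic characters when $q\equiv1\pmod4$, and proved the lower bound.

Put $\psi(y)=\exp(2\pi i\Tr_{\F_q/\F_p}(y)/p)$ for $y\in\F_q$. To $f\in\F_q[t]$ we attach the completely multiplicative function
\begin{equation}\label{chif}
\chi_f(F)=\psi\Big(\sum_{F(\alpha)=0}f(\alpha)\Big),
\end{equation}
where roots are counted with multiplicity. It depends only on the $\deg f$ coefficients of $F$ that follow the leading one. Such short interval characters \cite{Hayes} play the role of the functions $n^{it}$. If $p\nmid\deg f$ then $\chi_f$ is non-principal, and \eqref{weil} holds with $n=\deg f$ (see \cite{Weil}). By \eqref{gen} we then have
\begin{equation}\label{Lexp}
L(1,\chi_f)=\sum_{k\ge0}\sigma_{\chi_f}(k)=\exp\Big(\sum_{k\ge1}\frac{b_{\chi_f}(k)}k\Big).
\end{equation}

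\begin{theorem}\label{large}
Let $n$ be large and $m=\log_qn$. There is $f\in\F_q[t]$, of degree prime to $p$ and at most $n$, such that
\[
|L(1,\chi_f)|\ge e^\gamma\big(m+\sqrt m-\log_qm-O(1)\big).
\]
\end{theorem}

So \eqref{Lmodel} fails in this family, for every $q$. When $q$ is even, $\chi_f$ is quadratic. The curve $y^2+y=f(x)$ then has genus $g=(\deg f-1)/2$ and class number $q^gL(1,\chi_f)$. We obtain hyperelliptic curves of arbitrarily large genus with class number at least
\[
e^\gamma q^g\big(\log_qg+\sqrt{\log_qg}-O(\log\log g)\big).
\]
In particular, the counterpart of Lumley's conjecture in characteristic $2$ is false.

\section{Some Examples and Remarks}

\noindent This section reduces the study of $K(Q)$ to a question about traces, and gives the first examples of the construction behind our lower bounds. The reductions are standard, but we include their proofs.
\medskip

\noindent{\bf Remark 1}. The kernel of $(\F_q[t]/Q)^*\to(\F_q[t]/\rad Q)^*$ is a $p$-group. A non-principal character $\chi$ of order prime to $p$ is therefore a character modulo $\rad Q$. If the prime factors of $Q$ have degree at most $d$, then \eqref{ankeny} gives $k(\chi)\le2d+3$. So only characters of order $p$ need further attention.
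\medskip

\noindent{\bf Remark 2}. Put $Q_1=Q/\rad Q$ and $G=(\F_q[t]/Q)^*$. Let $f=B/Q_1$ with $\deg B<\deg Q_1$, and define $\chi_f(F)$ by \eqref{chif} for monic $F$ coprime to $Q$. \emph{Then $\chi_f$ is a character modulo $Q$, and every character of order $p$ has this form.}

Indeed, $f$ vanishes at infinity, so the residue theorem gives
\begin{equation}\label{schmid}
\sum_{F(\alpha)=0}f(\alpha)=-\sum_{Q(\theta)=0}\Res_\theta\Big(f\frac{F'}F\,dt\Big).
\end{equation}
The map $F\mapsto F'/F$ is a well defined homomorphism from $G$ to the additive group $\F_q[t]/Q_1$, which proves the first claim. Its kernel is $G^p$. To see this, write $\F_q[t]/P^e$ as $\kappa[u]/u^e$, where $\kappa$ is a finite field and $u=P$. Then $F'\equiv0\pmod{u^{e-1}}$ exactly when $F$ involves only powers of $u^p$, that is, when $F$ is a $p$-th power. Hence any character of $G$ of order $p$ is the restriction of an additive character of $\F_q[t]/Q_1$. The pairing $(A,B)\mapsto\sum_\theta\Res_\theta(AB\,dt/Q_1)$ on $\F_q[t]/Q_1$ is perfect, and the second claim follows.
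\medskip

\noindent{\bf Remark 3}. Subtracting $h^p-h$ from $f$ does not change $\chi_f$. If $f$ has a pole of order $pj$ at $P$, we can lower that order by taking $h=C/P^j$ for a suitable $C$ with $\deg C<\deg P$. So we may assume that every pole of $f$ has order prime to $p$.

Conversely, if $f$ has a pole of order $\nu$ at $P$ with $p\nmid\nu$, then $\chi_f$ is non-principal. Take $F\equiv1+CP^\nu$ modulo the power of $P$ in $Q$, and $F\equiv1$ modulo the rest of $Q$. The right side of \eqref{schmid} is then the trace to $\F_q$ of $-\nu C\cdot fP^\nu\bmod P$, and this takes every value as $C$ varies.

If $x\in\F_{q^k}$ has minimal polynomial $P\nmid Q$, then
\begin{equation}\label{trace}
\psi(T_kf(x))=\chi_f(P)^{k/\deg P}.
\end{equation}
Put $\tilde f=f+f^p+\dots+f^{q/p}$, so that $T_k\tilde f(x)=\Tr_{\F_q/\F_p}T_kf(x)$. By \eqref{trace},
\begin{equation}\label{vanish}
T_k\tilde f(x)=0\quad\text{whenever }k<k(\chi_f),\ x\in\F_{q^k}\text{ and }Q(x)\ne0.
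\end{equation}
A pole of $f$ of order $\nu$ gives a pole of $\tilde f$ of order $\nu q/p$, which is not divisible by $q$.
\medskip

\noindent{\bf Example 4}. On $\F_{q^{2g}}$ the monomials $x^{a+bq^g}$ and $x^{b+aq^g}$ are conjugate, so their difference has trace zero. For fixed $a\ne b$ its degree is $O(q^g)$, the square root of the size of the field. This familiar phenomenon, which also underlies the Hermitian curve, shows that \eqref{weil} can be sharp up to a constant. For a single degree, the extensions ramified at one place in which all other points split were studied by Lauter \cite{Lauter} and Auer \cite{Auer}. Theirs is the closest earlier work that we know to Theorem \ref{budget}. Treating exponents as circular strings of digits, as we do in Section \ref{secbudget}, is standard there and in the theory of cyclic codes.
\medskip

\noindent{\bf Example 5}. Two degrees can be handled at once. Write $[a,b,c;g,h]$ for the monomial with exponent $a+bq^g+cq^{g+h}$, and consider
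\[
f=\sum\big([a,b,c;g,h]-[a,b,c;h,g]\big),
\]
summed over the three cyclic shifts of $(a,b,c)$. On $\F_{q^{2g+h}}$ the monomial $[a,b,c;g,h]$ is conjugate to $[b,c,a;h,g]$. On $\F_{q^{g+2h}}$ it is conjugate to $[c,a,b;h,g]$. So $f$ has trace zero on both fields. Section \ref{secfinal} extends this alternating sum to any number of degrees. The cancellation is akin to that in the trace identities used to prove the Amitsur--Levitzki theorem \cite{Rosset}.
\medskip

\noindent{\bf Remark 6}. We do not improve \eqref{ankeny} for prime moduli. Our upper bounds produce a non-residue but give no cancellation in $b_\chi(k)$, so Littlewood's factor $2$ is also untouched. Our examples all have order $p$, and they do not decide Lumley's conjecture for odd $q$. The natural multiplicative version of the construction is a product of very many factors, whose degrees add up to more than we gain.

\section{Proofs of the upper bounds in Theorem \ref{budget} and Corollary \ref{tn}}\label{secbudget}

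\noindent The inequality \eqref{ineq} comes from a structural statement: every exponent occurring in $f$ must contain a separate long run of zero digits for each $k\in S$. We write integers in base $q$, starting from the units place, which is position $0$. The \emph{gaps} of a string of digits are the differences between the positions of consecutive non-zero digits.

\begin{lemma}\label{gaps}
Let $f=\sum c_ax^a\in\F_q[x]$, where $c_a=0$ unless $1\le a<q^{M+1}$ and $q\nmid a$. Suppose that $T_kf$ is constant on $\F_{q^k}$ for $k=k_1,\dots,k_j$, where $k_1>\dots>k_j>M$. Then every $a$ with $c_a\ne0$ has at least $j$ gaps of size at least $k_j-M$.
\end{lemma}

\begin{proof}
Let $k$ be one of $k_1,\dots,k_j$, and regard each $0\le b<q^k$ as a circular string of $k$ digits. The functions $x^b$ on $\F_{q^k}$ are linearly independent, and raising $x^b$ to the $q$-th power rotates the string. Hence, for every non-zero $b$,
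\begin{equation}\label{rot}
\sum_{i\in\Z/k\Z}c_{\rho^i(b)}=0,
\end{equation}
where $\rho$ denotes rotation by one place. A rotation can contribute only if it starts at a non-zero digit and has no non-zero digit beyond position $M$. It must therefore start just after a circular gap of size at least $k-M$.

Put $\tau=k_j-M$, and suppose that $c_a\ne0$. Cut the string of $a$ at its gaps of size at least $\tau$, obtaining blocks $B_1,\dots,B_r$. Each block begins and ends with a non-zero digit, and has all its gaps less than $\tau$. Let $\beta$ be the sum of all the gaps inside the blocks. We must show that $r>j$.

Let $v\in\Z^r$ and $1\le i\le r$. If $v_l\ge\tau$ for all $l\ne i$, let $c_i(v)$ be the coefficient in $f$ of the exponent with string
\[
B_{i+1},\dots,B_r,B_1,\dots,B_i,
\]
in which $B_l$ is followed by a gap of size $v_l$ for each $l\ne i$. Otherwise put $c_i(v)=0$. Then $c_i(v)$ does not depend on $v_i$, and it has finite support in the other coordinates. We claim that
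\begin{equation}\label{plane}
\sum_{i=1}^rc_i(v)=0\quad\text{whenever }\beta+v_1+\dots+v_r=k\in\{k_1,\dots,k_j\}.
\end{equation}
If every $v_l\ge\tau$, this is \eqref{rot} for the circular string with blocks $B_l$ and gaps $v_l$, since no other gap is as large as $k-M$. If some $v_l<\tau$, then $c_i(v)=0$ for $i\ne l$ by definition. Also $c_l(v)=0$, since the string in question would end in position $k-v_l>M$. This proves \eqref{plane}.

Now form the Laurent polynomials
\[
C_i=\sum_{\beta+v_1+\dots+v_r=0}c_i(v)\,y_1^{v_1}\cdots y_r^{v_r}.
\]
As $c_i(v)$ does not depend on $v_i$, the same sum over $\beta+v_1+\dots+v_r=k$ equals $y_i^kC_i$. Thus \eqref{plane} says that
\[
\sum_{i=1}^ry_i^{k_l}C_i=0\qquad(1\le l\le j).
\]
Suppose that $r\le j$. The determinant of $(y_i^{k_l})_{i,l\le r}$ is a signed sum of $r!$ distinct monomials, so it is non-zero, and every $C_i$ vanishes. But $c_a$ is a coefficient of $C_r$. Hence $r>j$.
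\end{proof}

\subsection{Proof of the inequality \eqref{ineq}}

Discard the constant term of $f$, and repeatedly replace any term $cx^{qa}$ by $cx^a$. This changes neither $S$ nor, since $q\nmid n$, the leading term. Let $k_1>\dots>k_s$ be any elements of $S$. By Lemma \ref{gaps}, the $j$-th largest gap of $n$ is at least $k_j-M$ for each $j\le s$. The gaps of $n$ add up to $M$, and \eqref{ineq} follows.

\subsection{Proof of the upper bound in Corollary \ref{tn}}

By Remarks 1--3 it is enough to treat $\chi=\chi_f$ with $f=g(1/t)$, where $g$ is a polynomial with $g(0)=0$, of degree $\nu<n$ prime to $p$. Put $K=k(\chi)-1$. By \eqref{vanish}, and since $g(0)=0$, the function $T_k\tilde g$ vanishes on $\F_{q^k}$ for all $k\le K$. Apply \eqref{ineq} to $\tilde g$, for which $M=\lfloor\log_q(\nu q/p)\rfloor\le m+1$. If $K>M$ we obtain $(K-M)^2/2\le M$. In all cases $k(\chi)\le m+\sqrt{2m+2}+2$, as required.

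\section{Smooth moduli: A key proposition}

\noindent When $f$ has many poles there is no convenient basis of monomials. We replace \eqref{rot} by an identity for residues.

Let $\Theta\subset\overline{\F}_q$ be a finite set stable under $\theta\mapsto\theta^q$. Let $f\in\F_q(t)$ vanish at infinity, and suppose that its poles lie in $\Theta$ and have order less than $q^M$. Let $k>M$. A \emph{test polynomial} is a polynomial $H$ over $\overline{\F}_q$ in $k$ variables, of degree less than $q$ in each, where the variables are arranged around an oriented circle.

Choose one of the variables, say $c$, and call it \emph{initial}. Number the variables $0,1,\dots,k-1$ around the circle, starting from $c$; these numbers are their \emph{positions}. For $\theta\in\Theta$, let $H_{c,\theta}(t)$ be obtained from $H$ by giving the variable in position $j$ the value
\begin{equation}\label{values}
t^{q^j}\quad\text{if }j<M,\qquad\qquad\theta^{q^j}\quad\text{if }j\ge M.
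\end{equation}
Finally, put
\[
R(H,c,\theta)=\Res_{t=\theta}\frac{f(t)H_{c,\theta}(t)}{\theta^{q^k}-t}\,dt.
\]

\begin{proposition}\label{key}
If $T_kf$ vanishes on $\F_{q^k}\setminus\Theta$, then for every test polynomial $H$ in $k$ variables,
\[
\sum_c\sum_{\theta\in\Theta}R(H,c,\theta)=0.
\]
\end{proposition}

\begin{proof}
Label the variables by $\Z/k\Z$. Let $H_c(t)$ be obtained by substituting $t^{q^j}$ for the variable $c+j$, for all $0\le j<k$. Then $\deg H_c<q^k$, and $H_c(x^{q^c})=H_0(x)$ for $x\in\F_{q^k}$. Therefore
\[
0=\sum_{x\in\F_{q^k}\setminus\Theta}H_0(x)T_kf(x)
=\sum_c\ \sum_{y\in\F_{q^k}\setminus\Theta}H_c(y)f(y).
\]
The differential $fH_c\,dt/(t^{q^k}-t)$ is regular at infinity, and has residue $-f(y)H_c(y)$ at each $y\in\F_{q^k}\setminus\Theta$. So the inner sum equals the sum of its residues at the points $\theta\in\Theta$.

At such a point, $f/(t^{q^k}-t)$ has a pole of order at most $q^M$. Since $t^{q^j}-\theta^{q^j}=(t-\theta)^{q^j}$, we may replace $H_c$ by $H_{c,\theta}$ without changing the residue. Moreover
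\[
\frac1{\theta^{q^k}-t}-\frac1{t^{q^k}-t}=\frac{(t-\theta)^{q^k}}{(\theta^{q^k}-t)(t^{q^k}-t)}
\]
vanishes at $\theta$ to order at least $q^k-2\ge q^M$. The residue is therefore $R(H,c,\theta)$.
\end{proof}

\section{Smooth moduli: Proof of the upper bound in Theorem \ref{main}}

\noindent We shall add up Proposition \ref{key} over a family of test polynomials with different numbers of variables, chosen so that exactly one term survives. This will prove the following.

\begin{lemma}\label{poles}
Let $\Theta$ be a set of elements of degree at most $d$ over $\F_q$, stable under $\theta\mapsto\theta^q$. Let $f\in\F_q(t)$ be non-zero, vanish at infinity, and have all its poles in $\Theta$. Let $A$ be the largest order of a pole of $f$. Suppose that $q\nmid A$, and that $q^{M-1}\le A<q^M$ with $M\ge100d$. Then for some $k\le M+3\sqrt{dM}+17d$, the function $T_kf$ does not vanish identically on $\F_{q^k}\setminus\Theta$.
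\end{lemma}

\subsection{Choosing the test polynomials}

Let $\omega$ be a pole of order $A$, and write $A=\sum_{j<M}a_jq^j$ in base $q$. Both $a_0$ and $a_{M-1}$ are non-zero. Choose an integer $\ell$ with
\[
\sqrt{dM}+12d\le\ell<\sqrt{dM}+13d
\]
such that $k_0=M+\ell$ is divisible by the degree of $\omega$. Note that $\ell+2\le M$.

If $U(t)$ has degree less than $q^j$, let $U^\flat$ be the polynomial in $j$ variables, of degree less than $q$ in each, with $U^\flat(t,t^q,\dots,t^{q^{j-1}})=U(t)$. Since $|\Theta|<q^{d+1}$, any function on $\Theta$ is given by a polynomial of degree less than $q^{d+1}$.

Arrange variables $Y_0,\dots,Y_{k_0-1}$ around a circle, and put $z=M+4d+1$. Choose $U$ of degree less than $q^{d+1}$ that equals $1$ at $\omega^{q^z}$ and vanishes on the rest of $\Theta$. Our basic test polynomial is
\[
G=U^\flat(Y_z,\dots,Y_{z+d})\prod_{j=0}^{M-1}\big(Y_j-\omega^{q^j}\big)^{a_j}.
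\]
We call $Y_z,\dots,Y_{z+d}$ the \emph{marker}. The \emph{outer arc} consists of the $\ell+2$ variables $Y_{M-1},Y_M,\dots,Y_{k_0-1},Y_0$. It has at least $4d+2$ variables on each side of the marker.

Put $w=\ell-4d-1\ge\sqrt{dM}$. Open a \emph{slot} between $Y_{j-1}$ and $Y_j$ for each $j=1,1+w,1+2w,\dots$ less than $M-1$, and also for $j=M-1$. The number $r$ of slots is at most $\sqrt{M/d}+2$. They divide the circle into the outer arc and some other arcs, each of which has at most $w$ variables.

For $\theta\in\Theta$, let $j(\theta)$ be the least multiple of the degree of $\theta$ that exceeds $d$. Then $d<j(\theta)\le2d$ and $j(\theta^q)=j(\theta)$. For $d<j\le2d$, choose $U_j$ of degree less than $q^{d+1}$ such that, on $\Theta$,
\[
U_j(\theta)=\begin{cases}-1&\text{if }j(\theta)=j,\\0&\text{otherwise.}\end{cases}
\]
Let $J=(j_1,\dots,j_r)$, where each $j_i$ is either $0$ or an integer in $(d,2d]$. For each $i$ with $j_i\ne0$, insert $j_i$ new variables in the $i$-th slot, and multiply $G$ by $U_{j_i}^\flat$ evaluated at these variables, taken in order. The result is a test polynomial $H^J$ in $k_J=k_0+j_1+\dots+j_r$ variables, and
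\[
M<k_J\le k_0+2dr\le M+3\sqrt{dM}+17d.
\]
By Proposition \ref{key}, Lemma \ref{poles} will follow once we show that
\begin{equation}\label{total}
\sum_J\sum_c\sum_{\theta\in\Theta}R(H^J,c,\theta)\ne0.
\end{equation}

\subsection{The terms that cancel}

Consider a term of \eqref{total}, and read the circle starting from its initial variable $c$. Call a slot \emph{free} if it does not contain $c$, and at least $M$ variables precede it. An empty slot immediately before $c$ is read last, and so is free.

Group together the terms that have a free slot as follows. Keep $\theta$ and $c$ fixed, let the number $j$ of variables in the first free slot vary, and keep all the other slots fixed. Nothing before this slot moves, so it remains the first free slot. These groups therefore partition the terms that have a free slot.

Suppose that $s\ge M$ variables precede the slot. If $j\ne0$, then by \eqref{values} the slot contributes the factor $U_j(\theta^{q^s})$. This is $-1$ if $j=j(\theta)$, and $0$ otherwise. Passing from $j=0$ to $j=j(\theta)$ increases the number of variables $k$, and the position of every later variable, by $j(\theta)$. Since $\theta^{q^{j(\theta)}}=\theta$, this changes neither the values \eqref{values} nor the denominator $\theta^{q^k}-t$. The terms $j=0$ and $j=j(\theta)$ thus cancel, and each group sums to zero.

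\subsection{The term that remains}

Now consider a non-zero term with no free slot. A slot that does not contain $c$ is preceded by fewer than $M$ variables, so it lies below position $M+2d$. A slot containing $c$ lies within the first $2d$ and the last $2d$ positions. Hence the positions in $[M+2d,k_J-2d)$ are filled by consecutive variables $Y_j$, with no slot between them.

There are at least $\ell-4d>w$ of these variables, so they lie in the outer arc. They omit at most $4d+2$ of its variables, and so they include the marker. Let $s\ge M$ be the position of $Y_z$. The marker contributes the factor $U(\theta^{q^s})$, and therefore
\begin{equation}\label{phase}
\theta^{q^s}=\omega^{q^z}.
\end{equation}

Suppose that one of $Y_{M-1}$ and $Y_0$ has position at least $M$. Consider the part of the outer arc joining it to $Y_z$. Both ends have position at least $M$, and the outer arc has at most $M$ variables. So this part cannot run through all the positions $0,\dots,M-1$, and hence it avoids them. By \eqref{values} and \eqref{phase}, either $Y_{M-1}$ receives the value $\omega^{q^{M-1}}$, or $Y_0$ receives the value $\omega^{q^{k_0}}=\omega$. As $a_{M-1}$ and $a_0$ are non-zero, the term vanishes, contrary to assumption.

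Thus the positions $0,\dots,M-1$ form an arc that contains $Y_0$ and $Y_{M-1}$ but avoids the marker. It must contain the arc from $Y_0$ to $Y_{M-1}$ through the slots, which has $M+j_1+\dots+j_r$ variables. So $J=0$ and $c=Y_0$. Then $s=z$, and \eqref{phase} gives $\theta=\omega$.

This term does have no free slot. It follows that the sum \eqref{total} equals
\[
R(G,Y_0,\omega)=\Res_{t=\omega}\frac{f(t)(t-\omega)^A}{\omega-t}\,dt.
\]
This is non-zero, because the pole of $f$ at $\omega$ has order exactly $A$. Lemma \ref{poles} is proved.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
By Remarks 1--3 it is enough to bound $k(\chi_f)$, where $f\ne0$ and every pole of $f$ has order prime to $p$ and less than $E$. Let $\Theta$ be the set of roots of $Q$. The largest order $A$ of a pole of $\tilde f$ satisfies $q\nmid A$ and $A<qE$. Define $M$ by $q^{M-1}\le A<q^M$, so that $M\le m+2$.

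If $M\ge100d$, then \eqref{vanish} and Lemma \ref{poles}, applied to $\tilde f$, give
\[
k(\chi_f)\le M+3\sqrt{dM}+17d\le m+O(\sqrt{dm}+d).
\]
If $M<100d$, we regard $\chi_f$ as a character modulo $(\rad Q)^{A+1}$. This modulus has degree at most $q^{M+d+1}$, so \eqref{ankeny} gives $k(\chi_f)\ll d$.
\end{proof}

\section{Final examples}\label{secfinal}

\noindent We now extend Example 5. This gives the converse in Theorem \ref{budget}, the lower bounds in Theorem \ref{main} and Corollary \ref{tn}, and Theorem \ref{large}.

\subsection{An alternating sum}

Let $s\ge1$. Fix integers $g_1>\dots>g_s\ge1$ and $u_0,\dots,u_s\ge0$ with $u_s=0$, and put
\[
N=u_0+\dots+u_s+g_1+\dots+g_s.
\]
Think of $s+1$ blocks, of widths $u_i$, arranged around a circle, with the index $i$ read modulo $s+1$. A permutation $\pi$ of $\{0,\dots,s\}$ tells us to cut the circle after the block $h=\pi^{-1}(0)$, and to leave a gap $g_{\pi(i)}$ after every other block $i$. Block $i$ then starts at the position $\lambda_i=\lambda_i(\pi)$ given by
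\begin{equation}\label{lambda}
\lambda_{h+1}=0,\qquad\lambda_{i+1}=\lambda_i+u_i+g_{\pi(i)}\quad(i\ne h).
\end{equation}
Note that $\lambda_h+u_h=N$. For $W\in\F_q[z_0,\dots,z_s]$ put
\[
W_\pi(x)=W\big(x^{q^{\lambda_0}},\dots,x^{q^{\lambda_s}}\big),
\qquad
f_W=\sum_\pi\sgn(\pi)W_\pi.
\]

\begin{lemma}\label{alt}
If $k=N+g_l$ with $1\le l\le s$, then $T_kf_W$ vanishes on $\F_{q^k}$.
\end{lemma}

\begin{proof}
Put $g_0=g_l$. Modulo $k$, the recurrence in \eqref{lambda} now holds for $i=h$ as well. So the sequence $(g_{\pi(i)})_i$ determines the $\lambda_i$ modulo $k$, up to a common translation. Such a translation does not change $T_kW_\pi$ on $\F_{q^k}$. Composing $\pi$ with the transposition of $0$ and $l$ preserves that sequence and reverses the sign, so the terms cancel in pairs.
\end{proof}

We must also know that $f_W$ does not collapse. We take $W=z_0z_s^aV$, where $V$ is one of
\[
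V^{(1)}=z_1\cdots z_{s-1},
\qquad
V^{(2)}=\prod_{(i,j)<(i',j')}\big(z_{i'}^{q^{j'}}-z_i^{q^j}\big).
\]
In $V^{(2)}$ the pairs $(i,j)$, with $0\le i\le s$ and $0\le j\le u_i$, are ordered lexicographically. Let
\[
Z_\pi=\{\lambda_i+j:0\le i\le s,\ 0\le j\le u_i\}=\{0=o_0<o_1<\cdots\}\subset[0,N]
\]
be the set of positions occupied by the blocks. Then
\begin{equation}\label{vdm}
V^{(2)}_\pi=\pm\prod_{\mu<\nu}\big(x^{q^{o_\nu}}-x^{q^{o_\mu}}\big),
\qquad
\deg V^{(2)}_\pi=\sum_\nu\nu q^{o_\nu}.
\end{equation}
Thus $\deg V_\pi<Dq^N$ for all $\pi$, where $D=2$ for $V^{(1)}$ and $D=2N$ for $V^{(2)}$.

\begin{lemma}\label{degree}
For either choice of $V$, and $a\ge2D+2$, we have $\deg f_W=aq^N+\Delta$. Here $\Delta$ does not depend on $a$, and it satisfies $\Delta\equiv1\pmod q$ and $1\le\Delta\le Dq^N$.
\end{lemma}

\begin{proof}
If $h\ne s$ then $\lambda_s\le N-1$, and so
\[
\deg W_\pi<q^N+aq^{N-1}+Dq^N\le aq^N.
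\]
If $h=s$ then $\lambda_0=0$ and $\lambda_s=N$. In this case $\deg W_\pi=1+aq^N+\deg V_\pi$, and $q$ divides $\deg V_\pi$. Among these permutations, the one that lists the gaps in decreasing order maximizes every $\lambda_i$. Any other makes some $\lambda_i$ with $1\le i\le s-1$ strictly smaller, and so makes $\deg V_\pi$ strictly smaller. Exactly one term of $f_W$ therefore has the largest degree, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{budget}]
If $S$ is empty, take $f=x$. Otherwise write $S=\{k_1>\dots>k_s\}$. Put $g_j=k_j-M$, $u_0=M-\sum g_j\ge0$, and $u_i=0$ for $i\ge1$, so that $N=M$. Apply Lemmas \ref{alt} and \ref{degree} with $V=V^{(1)}$ and $a=6$.
\end{proof}

\subsection{Covering all the small degrees}

Lemma \ref{alt} deals with degrees just above $N$. The factor $V^{(2)}$ can be made to deal with every degree up to $N$.

\begin{proposition}\label{space}
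Let $N\ge2$. There are an integer $K$, with $N+\sqrt N-3\le K\le N+\sqrt N$, and an $N$-dimensional space $\mathcal V\subset\F_q[x]$ with the following properties.
\begin{enumerate}
\item Every non-zero $f\in\mathcal V$ has degree prime to $p$ and at most $8Nq^N$, and $f(0)=0$.
\item For all $f\in\mathcal V$ and $1\le k\le K$, the function $T_kf$ vanishes on $\F_{q^k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s$ be the largest odd integer with $s(s+1)\le N$, and put $K=N+s$. Let the gaps $g_j$ be $s,s-1,\dots,1$. Put $u_i=0$ for odd $i$, $u_i=s$ for even $i\ne0$, and $u_0=s+N-s(s+1)$. These widths and gaps add up to $N$.

Let $\mathcal V$ be spanned by the polynomials $f_W$ with $V=V^{(2)}$ and $4N+2\le a\le5N+1$. By Lemma \ref{degree}, their degrees are distinct, congruent to $1$ modulo $q$, and at most $8Nq^N$. They are all divisible by $x$. This gives the dimension and (1). Lemma \ref{alt} gives (2) for $N<k\le K$.

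Now let $1\le k\le N$, and fix $\pi$. The set $Z_\pi$ contains $0$ and $N$, and its consecutive elements differ by at most $s$. Since $s+1$ is even, either the first block or the last block has even index. So $Z_\pi$ contains all the integers in $[0,s]$, or all those in $[N-s,N]$.

In the first case, let $o$ be the least element of $Z_\pi$ with $o\ge k$. Then $0\le o-k<s$, so $o-k\in Z_\pi$. The second case follows by reflection. Either way, $k$ is a difference of two elements of $Z_\pi$, and \eqref{vdm} shows that $V^{(2)}_\pi$ vanishes on $\F_{q^k}$. As this holds for every $\pi$, each $f_W$ vanishes on $\F_{q^k}$, and (2) follows.
\end{proof}

Given a large number $n=q^m$, let $N$ be the largest integer with $8Nq^N<n$. Then $N=m-\log_qm+O(1)$. Proposition \ref{space} supplies polynomials of degree less than $n$, with
\begin{equation}\label{Kvalue}
K=m+\sqrt m-\log_qm+O(1).
\end{equation}

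\begin{proof}[Proof of the lower bounds in Theorem \ref{main} and Corollary \ref{tn}]
We may assume that $E$ is large. Take $n=E$ above, and choose a non-zero $g\in\mathcal V$ and a prime $P$ with $P^E\mid Q$. The function $f=g(1/P)$ vanishes at infinity, and its only poles are the roots of $P$. They have order $\deg g$, which is prime to $p$ and less than $E$. By Remarks 2 and 3, $\chi_f$ is a non-principal character modulo $Q$.

For $k\le K$ and $x\in\F_{q^k}$ with $Q(x)\ne0$, we have $T_kf(x)=(T_kg)(1/P(x))=0$. By \eqref{trace}, $\chi_f$ equals $1$ on all primes of degree at most $K$ that do not divide $Q$. Hence $K(Q)>K$, and \eqref{Kvalue} gives the lower bound in Theorem \ref{main}. Corollary \ref{tn} is the case $Q=t^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
We average over $\mathcal V$ and use positivity, as in the resonance method (compare \cite{AMMP}). For $f\in\mathcal V$ we have
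\[
b_{\chi_f}(k)=\frac1{q^k}\sum_{x\in\F_{q^k}}\psi(T_kf(x)).
\]
This equals $1$ for $k\le K$. For each fixed $x$, the map $f\mapsto\psi(T_kf(x))$ is a character of the additive group $\mathcal V$, so its sum over $\mathcal V$ is non-negative. Removing $f=0$, we find that for every $k$ the average of $b_{\chi_f}(k)$ over the non-zero $f\in\mathcal V$ is real and at least $-1/(q^N-1)$. We use this for $K<k\le3m$.

For $k>3m$ we use \eqref{weil}, which shows that these terms contribute $O(n^{-1/2})$ to the sum in \eqref{Lexp}. Altogether,
\[
\frac1{q^N-1}\sum_{0\ne f\in\mathcal V}\log|L(1,\chi_f)|
\ge\sum_{k\le K}\frac1k-O\big(mq^{-N}+n^{-1/2}\big)
\ge\log K+\gamma-O\Big(\frac1K\Big).
\]
So some non-zero $f\in\mathcal V$ has $|L(1,\chi_f)|\ge e^\gamma K-O(1)$, and the theorem follows from \eqref{Kvalue}.
\end{proof}

\end{document}
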